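# Flat pieces of the asymptotic shape in first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study i.i.d. first-passage percolation on $\mathbb Z^d$, $d\ge2$, for any law on $[0,+\infty]$ whose time constant $\mu$ is a norm. Atoms and infinite values are allowed, and no moment is assumed. We prove that every segment in the boundary of the asymptotic shape lies in the percolation cone $\{\mu(x)=r\|x\|_1\}$, where $r$ is the bottom of the support of the law. In particular, in every dimension, the asymptotic shape of the chemical distance in supercritical percolation is strictly convex below the oriented threshold. Above that threshold, its only flat pieces are those on the $\ell^1$ sphere.

## 1. Introduction

Give the edges of $\mathbb Z^d$, $d\ge2$, independent passage times $t(e)$ with law $G$ on $[0,+\infty]$. We always assume that
$$G([0,+\infty))>p_c(d)\quad\text{and}\quad G(\{0\})<p_c(d).\tag{H}$$
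Travel times then grow linearly, at a rate given by a norm $\mu$ [7, 10]. Its unit ball $\mathcal B$ is the asymptotic shape. Garet, Marchand, Procaccia and Théret [11] showed that $\mathcal B$ depends continuously on $G$. Here we determine where $\partial\mathcal B$ can be flat.

### 1.1. Flat pieces in dimension $d\ge 2$

Write $|x|=\|x\|_1$ and $r=\min\operatorname{supp}G$. Then $\mu(x)\ge r|x|$, and we define the *percolation cone* by
$$\mathcal K=\{x\in\mathbb R^d:\mu(x)=r|x|\}.$$
In each orthant, $\mathcal K$ is convex and $\mu$ is linear on it. Durrett and Liggett [9] discovered that this produces flat pieces when the atom at $r$ is large. In the plane, Marchand [17] identified $\mathcal K$ through oriented percolation, and Auffinger and Damron [3] proved differentiability at its edge. It has long been conjectured that there are no other flat pieces; see the open questions in [4]. Lalley [15] obtained strict convexity under unproved hypotheses on geodesics and fluctuations.

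A recent preprint of OpenAI [18] proves strict convexity for exponential times on $\mathbb Z^2$, and differentiability for Gamma times on $\mathbb Z^2$. The second result was carried over to planar last-passage percolation in [13]. Spece [20] reports further drafts, which we have not consulted, stating strict convexity or curvature for other laws on $\mathbb Z^2$. All these works concern the plane. We prove the conjecture in all dimensions and for all laws.

**Theorem 1.1.** *Let $d\ge2$ and let $G$ satisfy* (H). *Every non-degenerate segment contained in $\partial\mathcal B$ is contained in $\mathcal K$.*

Let $\vec p_c(d)$ be the threshold of oriented bond percolation.

**Corollary 1.2.** *If $r=0$, or if $G(\{r\})<\vec p_c(d)$, then $\mathcal B$ is strictly convex.*

The law $p\delta_1+(1-p)\delta_{+\infty}$ gives the chemical distance in Bernoulli percolation. Let $\mathcal B_p$ be its shape.

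**Corollary 1.3.** *For $p_c(d)<p<\vec p_c(d)$, the shape $\mathcal B_p$ is strictly convex. For every $p>p_c(d)$, every segment of $\partial\mathcal B_p$ lies in $\{|x|=1\}$.*

**Corollary 1.4.** *The shape $\mathcal B$ is a polytope only if $G$ is a Dirac mass.*

These results are qualitative: we obtain no lower bound on the curvature.

### 1.2. Idea of the proofs

Suppose that a linear form $\ell\le\mu$ agrees with $\mu$ in two directions. We measure paths by their excess, that is, their passage time minus $\ell$ of their displacement.

We first show that the excess at distance $L$ is at most $L^{o(1)}$. Along a flat face, a path can move sideways at no first-order cost, so it can choose the best of many translates of a thin tube. By choosing repeatedly, it realizes a crossing of probability $2^{-u}$ at the price of about $u$ short sideways moves. Pieces of a very long geodesic have almost no excess on average and are thin at most scales. Realizing them bounds the excess at one scale by the excess at a much smaller scale.

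We then contradict this bound. If the face avoids $\mathcal K$, a geodesic can be shortened locally at many places. A multiscale entropy argument performs $L^c$ such shortenings at a polynomial cost in probability. If the face meets $\mathcal K$, geodesics may have no local shortening at all. In that case good paths are confined to thin slabs, and a second moment argument gains time by switching between slabs.

Several ingredients have known origins. Independent trials in parallel tubes are used in the differentiability proof of [18]. Recombining pieces of a long geodesic is Alexander's idea [1], and Lemma 2.1 is the rounding method of Beck and Fiala [5]. Local modifications of geodesics go back to van den Berg and Kesten [6], and the counting of disjoint crossings to Kesten [14]. The truncation step follows the block argument of [11].

Section 2 contains the preliminaries, and Section 3 reduces Theorem 1.1 to three propositions. Section 4 presents the selection among translates. Sections 5, 6 and 7 prove the three propositions.

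## 2. Definitions and preliminary results

Constants $c,C>0$ may change from line to line and never depend on the large parameter $L$. We set $B_L=[-L,L]^d$. An event is *negligible* if its probability is at most $\exp(-\log^3L)$. An *arc* is a subpath, and geodesics are self-avoiding.

### 2.1. A rounding lemma

A dyadic interval is a set $(i2^j,(i+1)2^j]$ with $i,j\ge0$.

**Lemma 2.1.** *Let $\zeta$ be an additive $\mathbb R^k$-valued function on dyadic intervals. Let $f_I\in[0,1]$ be weights on finitely many dyadic intervals of length $N$. Then*
$$\sum_If_I\zeta(I)=\sum_{J\in\mathcal J}\zeta(J)+\sum_{J\in\mathcal J'}f'_J\zeta(J),$$
*where the $J$ are disjoint dyadic subintervals and $f'_J\in[0,1]$. The family $\mathcal J$ has at most $2k$ intervals of each length less than $N$, and $\mathcal J'$ consists of at most $k$ unit intervals.*

*Proof.* The weights giving the same sum form a polytope. At a vertex of it, at most $k$ weights lie in $(0,1)$. Put the intervals of weight $1$ in $\mathcal J$, split the fractional ones in halves, and repeat with these halves. ∎

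### 2.2. Time constant and truncated passage times

Let $T$ denote passage times. Fix a large $M_0$, and let $\mathcal C$ be the infinite cluster of the edges with $t(e)\le M_0$. Let $\tilde a$ be the point of $\mathcal C$ closest to $a$, and put $\widetilde T(a,b)=T(\tilde a,\tilde b)$. We use the following results of [7], recalled in [11, Section 2.3]. The function $h(x)=\mathbb E\widetilde T(0,x)$ is subadditive, $\mu(x)=\lim h(nx)/n=\inf h(nx)/n$, and $\mathbb P(\widetilde T(0,x)>l)\le Ce^{-cl}$ for $l\ge C|x|$.

At scale $L$, put $K=\lceil\log^6L\rceil$ and call $e$ *heavy* if $t(e)\ge K$. Let $\tau(e)$ be $\min(t(e),K)$ rounded up to a multiple of $2^{-L}$. It takes finitely many values. Unless stated otherwise, times and geodesics refer to $\tau$.

**Lemma 2.2.** *Outside a negligible event, the following hold for all $a,b\in B_{L^2}$.*

1. *We have $|a-\tilde a|\le\log^5L$ and $|\tau(a,b)-\widetilde T(a,b)|\le\log^CL$. Geodesics from $\tilde a$ to $\tilde b$ have no heavy edge.*
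2. *Geodesics from $a$ to $b$ have at most $C|b-a|+\log^CL$ edges.*
3. *We have $|\tau(a,b)-\mu(b-a)|\le(1+|b-a|)^{1/2}\log^CL$.*

*Moreover $\mathbb E\tau(a,b)\ge\mu(b-a)-\log^CL$.*

*Proof.* Call a box of side $N_0$ good if two conditions hold in the tripled box. First, the finite edges form a unique cluster of diameter at least $N_0$, which crosses all the $3^d$ sub-boxes. Second, all finite edges have $t(e)\le M_0$. If $N_0$ and then $M_0$ are large, good boxes dominate a site percolation with parameter close to $1$; see [12, Section 7.4], [8] and [16].

Outside a negligible event, we therefore have the following in $B_{L^3}$. Every vertex is within $\log^5L$ of $\mathcal C$, and every path of finite edges with diameter at least $\log^5L$ meets $\mathcal C$. By [2], two points $y,y'\in\mathcal C$ are joined in $\mathcal C$ by at most $C(|y-y'|+\log^5L)$ edges. By [14, Proposition 5.8], every self-avoiding path with $n\ge\log^5L$ edges has time at least $cn$. This gives (2).

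Suppose that a geodesic has $j\ge1$ heavy edges between consecutive visits $y,y'$ to $\mathcal C$. Then $|y-y'|\le Cj\log^5L$, so a path in $\mathcal C$ costs less than $jK$, which is absurd. This gives (1), and also the last assertion, since $h\ge\mu$.

By Talagrand's inequality [21, Theorem 8.1.1], a minimum of $\tau$ over paths with at most $n$ edges deviates from its median by more than $l$ with probability at most $4\exp(-l^2/4K^2n)$. Hence (3) holds with $h$ in place of $\mu$.

It remains to bound $h-\mu$. Let $n=|x|$ be large, and work at scale $L=n$. Take a typical geodesic from $0$ to $nx$, indexed by its edges. Apply Lemma 2.1 to displacement, time and length, with constant weights $1/n$ on intervals of length about $n$. We get $O(\log n)$ arcs with $O(n)$ edges, total displacement $x+O(1)$, and total time $\tau(0,nx)/n+O(K)$. Subadditivity gives
$$h(x)\le h(nx)/n+n^{1/2}\log^Cn.$$
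Iterating the map $x\mapsto|x|x$ yields $h(x)\le\mu(x)+|x|^{1/2}\log^C|x|$. ∎

### 2.3. Faces, levels and excess

Until the end of the paper, $\ell\le\mu$ is a linear form whose face $F=\{\mu=\ell\}$, a closed convex cone, contains two linearly independent vectors $v,w$. By symmetry we assume $\ell(e_1)\ge\dots\ge\ell(e_d)\ge0$. Let
$$\lambda(x)=\sum_{i:\ \ell(e_i)=\ell(e_1)}x_i .$$
A point $x\in F$ maximizes $\ell$ over its signed permutations. Hence the coordinates appearing in $\lambda(x)$ are nonnegative and dominate the others in absolute value. So $\lambda>0$ on $F\setminus\{0\}$, and compactness gives
$$\lambda(x)\ge c|x|-C(\mu(x)-\ell(x)).\tag{2.1}$$
We normalize $\lambda(v)=\lambda(w)=1$.

The *level* of a vertex is its value of $\lambda$. The *layer* of an edge is the larger level of its endpoints. For $y\in\mathbb R^d$, let $[y]$ be a nearest lattice point of level $\lfloor\lambda(y)\rfloor$. Two vertices $a,b$ of level $s$ are joined by $|b-a|$ edges of layer $s$.

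A path $\gamma$ with displacement $x$ has *excesses* $X(\gamma)=\tau(\gamma)-\ell(x)$ and $\hat X(\gamma)=T(\gamma)-\ell(x)$. We put $X(a,b)=\tau(a,b)-\ell(b-a)$. For $\lambda(a)<\lambda(b)$, we define $\tau^\circ(a,b)$ and $X^\circ(a,b)$ using only the layers in $(\lambda(a),\lambda(b)]$. By (2.1) and Lemma 2.2, outside a negligible event, every geodesic $\gamma$ in $B_{L^2}$ with $n$ edges and displacement $x$ satisfies
$$\lambda(x)\ge c_1n-CX(\gamma)-\log^CL.\tag{2.2}$$

Let $A_0=2d+2$. Let $\Psi(L)$ be the supremum of the $\theta$ for which there is an $x$ with
$$\mathbb P(\text{some path in }B_L\text{ from }0\text{ to }x\text{ has }\hat X\le-\theta)\ge L^{-A_0}.$$
The function $\Psi$ is nondecreasing, and $0\le\Psi(L)\le CL$.

**Lemma 2.3.** *For every integer $k\ge1$, the probability that some path in $B_{L/2}$ has $\hat X\le-k(\Psi(L)+C)$ is at most $L^{-k}$.*

*Proof.* We may take the path self-avoiding. One step lowers $\hat X$ by at most $\ell(e_1)$. So the path begins with $k$ consecutive arcs, each with $\hat X\le-\Psi(L)-1$. The BK inequality bounds the probability by $(L+1)^{d(k+1)}L^{-A_0k}$. ∎

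With Lemma 2.2(1), this shows that for $L\le L'\le L^2$, with probability at least $1-L^{-k}$,
$$X(a,b)\ge-C_k\Psi(CL')-\log^CL\qquad(a,b\in B_{L'}).\tag{2.3}$$

A *sector* $\mathcal S$ is a cone generated by two independent vectors in the relative interior of the cone generated by $v,w$. Its *lattice points* are the $[y]$ with $y\in\mathcal S$ and $\lambda(y)\ge1$. We say that $\mathbf S(\alpha)$ holds if, for every sector, every $k$ and all large $L$:

- **(a)** $\Psi(L)\le L^\alpha$;
- **(b)** $\mathbb P(X(0,x)>L^\alpha)\le L^{-k}$ for all lattice points $x$ of the sector with $\lambda(x)\le L$.

Lemma 2.2 gives $\mathbf S(0.51)$. The excess is additive along a path. So, under $\mathbf S(\alpha)$, (2.3) shows that with probability $1-O(L^{-k})$,
$$\text{every arc of a geodesic from }0\text{ to such an }x\text{ has }|X|\le C_kL^\alpha.\tag{2.4}$$

## 3. Proof of Theorem 1.1 and of its corollaries

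We state three propositions, all in the setting of Section 2.3.

**Proposition 3.1.** *The property $\mathbf S(\alpha)$ holds for every $\alpha>0$.*

**Proposition 3.2.** *We have $F\cap\mathcal K\ne\{0\}$.*

**Proposition 3.3.** *If $F\cap\mathcal K\ne\{0\}$, then $F\subset\mathcal K$.*

*Proof of Theorem 1.1.* Given a segment of $\partial\mathcal B$, take $\ell\le\mu$ equal to $\mu$ at its midpoint. Then $F$ contains the segment, whose endpoints are linearly independent. By Propositions 3.2 and 3.3, $F\subset\mathcal K$. ∎

*Proof of the corollaries.* If $r=0$, then $\mathcal K=\{0\}$. Otherwise let $\mu'\le\mu$ be the time constant of the times $\min(t(e),r+1)$. If $G(\{r\})<\vec p_c(d)$, then [6, Lemma 5.5] gives $\mu'(x)\ge(r+c)|x|$, so again $\mathcal K=\{0\}$. This proves Corollaries 1.2 and 1.3.

If $\mathcal B$ is a polytope, all its facets lie in $\mathcal K$, so $r>0$ and $\mu'(e_1)=r$. A path from $0$ to $ne_1$ with time at most $(r+\varepsilon)n$ has at most $\varepsilon n/r$ steps other than $e_1$. There are $e^{o_\varepsilon(1)n}$ such paths. If $G\ne\delta_r$, each self-avoiding one is that fast with probability at most $e^{-cn}$. Hence $\mu'(e_1)>r$, a contradiction. ∎

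## 4. Selection among translates

In Sections 4 and 5 we assume $\mathbf S(\alpha)$, with $0<\alpha\le0.51$. We fix a sector $\mathcal S$ and a vector $z$ of level $1$ in its relative interior, and we set
$$D=L^\alpha\log L,\qquad\Delta=L^{0.51\alpha}.$$

### 4.1. Crossings and hops

Put $C_1=3/c_1$. A self-avoiding path is *tame* if each of its arcs, with $n$ edges and displacement $x$, satisfies
$$\lambda(x)\ge c_1n-D,\qquad\text{and}\qquad\tau(\text{arc})\ge\mu(x)-\Delta\ \text{ if }n\le C_1D.$$
This depends only on the path and its own passage times. By (2.2) and Lemma 2.2, outside a negligible event, a geodesic in $B_{CL}$ whose arcs all have $X\le CL^\alpha$ is tame. A *crossing* of $(s,t]$ is a tame path that starts at level $s$ and ends at its first visit to level $t$.

We write $Y\preceq(g,\varepsilon)$ if $\mathbb P(Y>gl)\le e^{-l}+\varepsilon$ for all $l\ge1$. By a union bound, a sum of $q$ such variables is $\preceq(gq(1+\log q),q\varepsilon)$.

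We say that $\mathbf H(m;g,\varepsilon)$ holds if $X^\circ(0,x)\preceq(g,\varepsilon)$ for all lattice points $x$ of $\mathcal S$ with $\lambda(x)\le m$. We always take $g\ge\Delta$ and $\varepsilon\ge\exp(-\log^3L)$. A *hop* is an optimal path for $\tau^\circ$ whose displacement is such an $x$.

### 4.2. Realizing a rare crossing

A finite set of edges $\mathcal T\subset B_{CL}$ has *width* $W$ if it is disjoint from its translates by all lattice vectors of level $0$ and norm at least $W$.

**Lemma 4.1.** *Let $\mathcal T$ have width $W\ge D$, let $s<t$, and let $\Pi$ be a set of triples $(a,b,\theta)$. Let $A$ be the event that $\mathcal T$ contains a crossing of $(s,t]$ whose endpoints and time form a triple of $\Pi$. Suppose that $\mathbb P(A)\ge2^{-u}$, where $1\le u\le\log^2L$. Let $M$ and $h$ be positive integers with $CuMW\le h\le L$, assume $\mathbf H(h;g,\varepsilon)$, and put $P=[hz]$.*

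*Then there is $Y\preceq(Cu^2g,Cu\varepsilon)$ such that, outside an event of probability $(u+1)2^{-M}+\varepsilon$, some $(a,b,\theta)\in\Pi$ satisfies*
$$\tau^\circ(a,b+P)\le\theta+\ell(P)+Y.$$

*Proof.* Put $H=\lfloor h/(2u+2)\rfloor$. For $1\le i\le M$ let
$$z_i=\Big[Hz+2iW\frac{w-v}{|w-v|}\Big].$$
These are lattice points of $\mathcal S$ of level $H$, and the sets $\mathcal T+z_i$ are disjoint. We construct a configuration $\xi\in A$ on $\mathcal T$, mostly by copying translates of the actual environment.

*The exploration.* Put $t_0=s$ and $Z_0=0$. Choose $\xi$ on the layers up to $s+1$ so as to maximize the conditional probability of $A$.

At stage $j\ge1$, the configuration $\xi$ is known on the layers up to $t_{j-1}+1$. Let $V_j$ be the conditional probability of $A$ given these values. Candidate $i$ continues $\xi$, layer by layer, by copying the actual times on $\mathcal T+Z_{j-1}+z_i$. It is *ready* at level $n\ge t_{j-1}+1$ in either of two cases:

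- $n<t$, and some value of layer $n+1$ would make the conditional probability of $A$ at least $2V_j$;
- $n=t$, and $A$ occurs.

Run the $M$ candidates simultaneously, and stop at the first level $t_j$ at which one of them, say $i$, is ready. Keep its layers and put $Z_j=Z_{j-1}+z_i$. If $t_j=t$, the exploration ends. Otherwise give layer $t_j+1$ of $\xi$ the favourable value, regardless of the actual times.

Along one candidate, the conditional probability of $A$ is a martingale starting from $V_j$. It is less than $2V_j$ when the candidate first becomes ready, and it ends at $0$ if the candidate never does. Thus each candidate becomes ready with probability at least $1/2$. The candidates read disjoint sets of unread edges, so a stage fails with probability at most $2^{-M}$. Since $V_1\ge2^{-u}$ and $V_{j+1}\ge2V_j$, the number $k$ of stages is at most $u+1$.

*The path.* Suppose that no stage fails. Choose, as a function of $\xi$, a crossing $\gamma$ witnessing $A$. Let $p_j$ be its first vertex of level $t_j$, so that $p_0=a$ and $p_k=b$. For $j=1,\dots,k$, hop from $p_{j-1}+Z_{j-1}$ to $p_{j-1}+Z_j$, and then follow the translate by $Z_j$ of the arc from $p_{j-1}$ to $p_j$.

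By tameness, after its first $C_1D$ edges this arc uses only layers in $(t_{j-1}+1,t_j]$, which were copied. Replace those first edges (all of them, if the arc is shorter) by an actual geodesic. Outside a negligible event, Lemma 2.2 and tameness show that this costs at most $2\Delta$ more than in $\xi$. The replacement has $O(D)$ edges, so it stays in the layers $(s,t+h]$.

Finally hop from $b+Z_k$ to $b+P$. This displacement has level at least $h/2$. It is a lattice point of $\mathcal S$ up to a rounding error, which costs $O(Ku)$.

The $j$-th hop uses the layers $(t_{j-1}+(j-1)H,\,t_{j-1}+jH]$, and the last one uses $(t+kH,t+h]$. None of these layers was read. Conditionally on the exploration, the excess of each hop is therefore $\preceq(g,\varepsilon)$. Summing the contributions proves the lemma. ∎

Call $(x,\theta)$ *plausible* if, with probability at least $L^{-4d-4}$, there is a crossing from $0$ to $x$ with time at most $\theta$.

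**Corollary 4.2.** *Let $(x,\theta)$ be plausible, with $\lambda(x)\le m$ and $m\ge D$. Let $m\log^6L\le h\le L$, and assume $\mathbf H(h;g,\varepsilon)$. Then*
$$\mathbb P\big(\tau^\circ(0,x+[hz])>\theta+\ell([hz])+g\log^7L\big)\le\varepsilon\log^2L.$$

*Proof.* The crossing stays in $B_{Cm}$. Apply Lemma 4.1 with $W=Cm$, $u=C\log L$ and $M=\lceil\log^4L\rceil$. ∎

## 5. Fluctuations along a face, proof of Proposition 3.1

It suffices to prove that $\mathbf S(\alpha)$ implies $\mathbf S(0.7\alpha)$. Take $L$ a power of $2$. Fix a small $\delta>0$ and an integer $A>9+11/\delta$. From now on constants may depend on $A$, but the explicit powers of $\log L$ do not.

Choose powers of $2$, denoted $\rho$, $R$ and $\varrho$, within a factor $2$ of $\log^{-1/8}L$, $\log^{1/64}L$ and $\log^{-A}L$ respectively. We consider the scales
$$N=2^j\in[D\log^{A+1}L,\ L^{3/4}],\qquad n=\varrho N.$$

### 5.1. Reference geodesics

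Choose $v_1,v_2$ of level $1$, generating a sector that contains $\mathcal S\setminus\{0\}$ in its relative interior. We do the following for each of them, and describe it for $v_1$.

Take a geodesic $\gamma$ from $0$ to $[Lv_1]$. Let $Y_t$ be its first vertex of level $t$, and put
$$\Gamma_t=(Y_t,\tau(\gamma[0,Y_t]))\in\mathbb R^{d+1}.$$
For $J=(s,t]$, set $\zeta(J)=\Gamma_t-\Gamma_s$ and $\gamma_J=\gamma[Y_s,Y_t]$. For $y\in\mathbb R^d$, write $\bar y=(y,\ell(y))$. With probability tending to $1$:

- **(P1)** $\gamma$ is tame and $\Gamma_L=L\bar v_1+O(D)$.
- **(P2)** For every $J$, the displacement of $\gamma_J$ and its time, rounded up to an integer, form a plausible pair.

Indeed, (P1) follows from (2.4). Property (P2) is a union bound over starting points and implausible pairs.

*Straightness.* Let $U(J)=(Y_t-Y_s)/(t-s)$. By (P1), $U(J)$ is bounded when $|J|\ge D$. The value of $U$ on a dyadic interval is the mean of its values on the two halves. Let $d_i$ be the mean square Euclidean distance between $U$ on an interval of length $2^i$ and $U$ on its parent. Orthogonality of martingale increments gives $\sum_{2^i\ge D}d_i\le C$.

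Call $j$ *good* if, for both geodesics, $\sum_{\rho N\le2^i<N}d_i\le\rho^3$. At most $\log^{1/2}L$ indices are not good.

Call a dyadic interval $I$ of length $N$ *straight* if $\gamma_I$ stays within $C\rho N$ of the line through its endpoints. If $j$ is good, Markov's inequality shows that all but a proportion $\rho$ of these intervals are straight. Call $J$ *narrow* if $\gamma_J$ stays within $C_2\rho N$ of the line through its endpoints. For $C_2$ large, $J$ is narrow whenever it lies in a straight interval or $|J|\le\rho N$.

*Cells.* Let $k=L/n$. For the $k$ dyadic intervals $I$ of length $n$, put $\zeta^*(I)=\zeta(I)-n\Gamma_L/L$. These vectors lie in the $d$-dimensional space $E=\{\lambda=0\}\times\mathbb R$. Define the symmetric convex set
$$Z=\Big\{\frac1k\sum_If_I\zeta^*(I)+y:\ |f_I|\le1,\ y\in E,\ |y|\le1\Big\}.$$
For a suitable $C$, the set $Z$ lies in the convex hull of the integer points of $CZ$. Among these points choose $b_1,\dots,b_d$ with maximal absolute determinant. By Cramer's rule, every point of $Z$ has coordinates in $[-1,1]$ in this basis. Choosing signs for the $f_I$, we see that each coordinate of $\zeta^*(I)$ has mean absolute value at most $1$.

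Tile $E$ by the integer translates of the parallelepiped spanned by the $b_i$. These *cells* are indexed by $\mathbb Z^d$. Let $\Gamma'$ be $\Gamma_L$ with its last coordinate rounded to an integer, and let $c_t$ be the cell of $\Gamma_t-t\Gamma'/L$. Then
$$\sum_{i<k}|c_{(i+1)n}-c_{in}|\le Ck.\tag{5.1}$$
Two points of the same cell differ by an element of $CZ$, whose spatial part has norm $O(n)$.

For a dyadic $J=(s,t]$ with $n\le|J|\le N$, we define an event $A_J$, in which $(b_i)$, $\Gamma'$, $c_s$ and $c_t$ are treated as fixed parameters. It is the event that some crossing of $J$, with endpoints $a,b$ and time $\theta$, stays within $C_2\rho N$ of the line $ab$ and satisfies, for some $\sigma\in\mathbb R$,
$$(a,\sigma)-s\Gamma'/L\in c_s,\qquad(b,\sigma+\theta)-t\Gamma'/L\in c_t.\tag{5.2}$$
All such crossings lie in one set of width $C\rho N$. If $J$ is narrow, then $\gamma_J$ witnesses $A_J$.

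Let $u=C_3\log\log L$. Call $I$, of length $N$, *irregular* if it contains a narrow dyadic $J$ with $|J|\ge n$ and $\mathbb P(A_J)<2^{-u}$. For $C_3$ large, with probability tending to $1$:

- **(P3)** At every scale $N$, the proportion of irregular intervals is at most $\varrho$.

To see this, fix a length $m\in[n,N]$ and put $q=\lceil\varrho^2L/(m\log L)\rceil$, so that $q\ge L^{1/5}$. Suppose that $q$ narrow intervals of length $m$ have $\mathbb P(A_J)<2^{-u}$. Then the corresponding events occur disjointly. There are at most $L^C$ choices for $(b_i)$ and $\Gamma'$, and at most $(\log^CL)^q$ choices for the intervals. By (5.1), there are at most $(Ck/q)^{2dq}\le(\log^CL)^q$ choices for their cells. Reimer's inequality [19] bounds the probability by $L^C(2^{-u}\log^CL)^q$. Summing over $m$ and $N$ gives (P3).

We now fix one realization of each reference geodesic satisfying (P1)–(P3). All later probabilities refer to an independent environment.

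### 5.2. Short pieces and corrections

For $\zeta=(x,\theta)$ with $\lambda(x)\ge1$, put $\operatorname{Err}(\zeta)=\tau^\circ(0,[x])-\theta$. By concatenation, the error of a sum is at most the sum of the translated errors, plus $O(K)$ per term. Changing $\zeta$ by a vector of level $0$ and norm $O(1+ND/L)$ changes the error by at most $\Delta$. This uses $\alpha-1/4<0.51\alpha$.

Put $h_1=\lceil n\log^9L\rceil$ and assume $\mathbf H(h_1;g',\varepsilon)$.

**Lemma 5.1.** *Let $\zeta$ be a sum of at most $\log^2L$ vectors $\zeta(J)$ with $|J|\le n$, and of $O(1)$ vectors $f\zeta(J)$ with $|J|=1$ and $f\in[0,1]$. Then*
$$\mathbb P\big(\operatorname{Err}(\zeta+h_1\bar z)>g'\log^{10}L\big)\le L\varepsilon.$$

*Proof.* Apply (P2) and Corollary 4.2 to each $\zeta(J)$ of the first kind. This uses at most half of the padding $h_1\bar z$.

The fractional terms add up to some $(x',\theta')$ with $|x'|\le CD$. Tameness and convexity of $\mu$ give $\theta'\ge\mu(x')-C\Delta$. Travel $[x']$ along an unrestricted geodesic, placed between two hops which share the remaining padding. Lemma 2.2 controls its time and keeps it in the allowed layers. ∎

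**Lemma 5.2.** *Outside an event of probability $L^C\varepsilon$, for every $\zeta=(y,\theta)\in CZ$ with $y\in\mathbb Z^d$, and from every starting point in $B_{CL}$,*
$$\operatorname{Err}(\zeta+2h_1\bar z)\le2g'\log^{10}L.$$

*Proof.* Write $\zeta=(C/k)\sum f_I\zeta^*(I)+O(1)$, and let $\bar f$ be the mean of the $f_I$. Then
$$\zeta+2Cn\Gamma_L/L=\frac Ck\sum_I(f_I-\bar f+2)\,\zeta(I)+O(1).$$
These weights are nonnegative and have bounded sum. Lemma 2.1 puts the right-hand side in the form required by Lemma 5.1. By (P1), one more hop, with displacement $h_1z-2Cnv_1\in\mathcal S$, completes the path. Take a union bound over starting points and over $y$, using the least admissible $\theta$ for each $y$. ∎

### 5.3. Passing to a larger scale

**Lemma 5.3.** *Suppose that $j$ is good and that $\mathbf H(N/R;g,\varepsilon)$ and $\mathbf H(h_1;g',\varepsilon)$ hold. Then $\mathbf H(N;g'',L^C\varepsilon)$ holds with*
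$$g''=(\log\log L)^Cg+g'\log^{11}L.$$

*Proof.* Let $x$ be a lattice point of $\mathcal S$ with $N/R\le\lambda(x)\le N$, and put $H=\lceil\rho^{1/2}N\rceil$. Since $H=o(N/R)$, we can write
$$x=\beta_1v_1+\beta_2v_2+Hz+O(1),\qquad\beta_1,\beta_2\in[0,N].$$
We explain how to travel $\beta_1v_1$; the second term is treated in the same way.

Apply Lemma 2.1 with the constant weight $\beta_1/L$ on the intervals of length $N$. Use the vector $\zeta(J)$ together with two more coordinates: the length of $J$ lying in non-straight intervals, and its length lying in irregular intervals. This decomposes $\beta_1\Gamma_L/L=\beta_1\bar v_1+O(ND/L)$.

The two extra coordinates have totals at most $\rho N$ and $n$. Hence every selected $J$ is narrow, and every selected $J$ with $|J|>n$ has $\mathbb P(A_J)\ge2^{-u}$. There are $O(\log\log L)$ such long intervals. All the remaining terms are handled by Lemma 5.1.

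For a long $J=(s,t]$, apply Lemma 4.1 to a suitable translate of $A_J$, with $W=C\rho N$, $M=R^2$ and $h=\lceil\rho^{2/3}N\rceil$. It provides $(a,b,\theta)$ satisfying (5.2). The vectors
$$(a,\sigma)-\Gamma_s\qquad\text{and}\qquad\Gamma_t-(b,\sigma+\theta)$$
belong to $CZ$, and their sum with $(b-a,\theta)$ is exactly $\zeta(J)$. We travel them before and after the selected path, using Lemma 5.2. This realizes $\zeta(J)+(4h_1+h)\bar z$.

The total padding used is $o(H)$, and a last hop supplies the rest. So, outside an event of probability $2^{-R^2}\log L+L^C\varepsilon$,
$$X^\circ(0,x)\le Y+\tfrac12g'\log^{11}L,\qquad Y\preceq\big((\log\log L)^Cg,\ L^C\varepsilon\big).$$
After doubling the constants, this gives the required tail bound for $1\le l\le R$.

For $l>R$, split $x$ into $R$ hops of level at most $N/R$. They use disjoint layers and are independent. Outside an event of probability $R\varepsilon$, their excesses can be bounded by $g(1+E_i)$, with $E_i$ independent standard exponentials. We have
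$$\mathbb P\Big(\sum E_i>2R+2l\Big)\le2^Re^{-R-l}\le e^{-l}.$$
Including the rounding costs, $\mathbb P(X^\circ(0,x)>6gl)\le e^{-l}+R\varepsilon$. ∎

### 5.4. End of the proof

For $m\le2D\log^{A+1}L$, the property $\mathbf H(m;\Delta,\exp(-\log^3L))$ holds. Indeed, cut $[0,x]$ into $O(\log L)$ pieces, each much shorter than its distance to the boundary of the slab, and two end pieces of length $\log^CL$. Use Lemma 2.2 on the former and the bound $\tau(e)\le K$ on the latter.

Let $N_j$ be the number of indices up to $j$ that are not good, and put
$$g_j=\Delta\,2^{\delta j}\,5^{N_j},\qquad\varepsilon_j=L^{Cj}\exp(-\log^3L).$$
Then $\mathbf H(2^j;g_j,\varepsilon_j)$ holds for $2^j\le L^{3/4}$, by induction. At a good index, Lemma 5.3 applies, because $(\log\log L)^CR^{-\delta}$ and $(h_1/N)^\delta\log^{11}L$ tend to $0$. At any other index, concatenate two hops. Thus
$$\mathbf H\big(L^{3/4}/2;\ \Delta L^\delta,\ \exp(-\tfrac12\log^3L)\big)\quad\text{holds}.\tag{5.3}$$

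Given a large $L'$, let $L$ be the least power of $2$ with $L^{0.74}\ge L'$. For small $\delta$, we have $\Delta L^{2\delta}\le(L')^{0.7\alpha}$. By Lemma 2.2(1), the truncated times at the scales $L$ and $L'$ differ by at most $\log^CL$. So (5.3) gives part (b) of $\mathbf S(0.7\alpha)$.

For part (a), suppose that $\Psi(L')>\theta:=\Delta L^{2\delta}$. Then some $x\in B_{L'}$ has $X(0,x)\le1-\theta$ with probability at least $L^{-A_0}$. By (2.3), the geodesic is also tame on at least half of this event. A tame arc whose displacement has level at most $1$ has $X\ge-\Delta$. So $\lambda(x)>1$, and stopping the geodesic when it reaches level $\lambda(x)$ gives a crossing with $X\le1+\Delta-\theta$.

Fixing its endpoint, we obtain a plausible pair. Corollary 4.2 and (5.3) then give a point $y\in B_L$ with $X(0,y)\le-\theta/2$, outside an event of superpolynomially small probability. Hence $\mathbb EX(0,y)\le-\theta/3$, contradicting the last assertion of Lemma 2.2. ∎

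## 6. Faces that avoid the cone, proof of Proposition 3.2

Suppose that $F\cap\mathcal K=\{0\}$. Then $G$ is not a Dirac mass. By compactness there are $C_0>0$ and an arbitrarily small $\eta>0$ such that
$$\mu(x)+C_0(\mu(x)-\ell(x))\ge(r+3\eta)|x|\qquad(x\in\mathbb R^d).\tag{6.1}$$
We break ties by adding to the edges fixed infinitesimal weights, proportional to distinct powers of $2$. Geodesics are then unique in any finite subgraph, and their arcs are geodesics.

### 6.1. Modification of a geodesic

We shall fix a small $\varepsilon$, then a large $M$, and put $Q_a=a+B_{CM}$. A vertex $a$ is *regular* if:

- **(R1)** every self-avoiding path from $a$ with $M$ edges and displacement $x$ has time at least $\max(c_0M,\mu(x)-\varepsilon M)$;
- **(R2)** every $p\in\partial Q_a$ is joined to $a$ in $Q_a$ by a path of time less than $S(|p-a|-2M)$.

We can choose $c_0$, $C$ and $S\ge r+\eta$ so that $\mathbb P(\tau(e)\ge S)$ is bounded below uniformly in $L$, and so that $a$ is irregular with probability smaller than any power of $1/M$. For (R1), use [14, Proposition 5.8] and Lemma 2.2 at scale $M$. For (R2), use one fixed shortest lattice path to each $p$, and distinguish three cases.

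- If $G$ has bounded support, take $S$ strictly between the mean and the maximum of the support. Hoeffding's inequality applies.
- If $G(\{+\infty\})>0$, take $S=K$. Apply the same inequality to the number of edges with $t(e)>M_0$.
- Otherwise, take a constant $S$ so large that all edges of $Q_a$ have time less than $S/2$, except with probability $e^{-M}$.

Outside a negligible event, every self-avoiding path in $B_{CL}$ with $n\ge L^{1/4}$ edges has at most $\varepsilon n$ irregular vertices. Otherwise it contains $q\ge c\varepsilon n/M^d$ of them with disjoint boxes. There are at most $L^C(Cn/q)^{dq}$ possible sequences of such vertices, and the events are independent.

A vertex $\gamma_i$ of a geodesic is *improvable* if it is regular and
$$\tau(\gamma[i,i+M])\ge(r+\eta)|\gamma_{i+M}-\gamma_i|+\eta.$$
If $\gamma_i$ is regular but not improvable, (R1) gives $|\gamma_{i+M}-\gamma_i|\ge cM$. Then (6.1) gives $X(\gamma[i,i+M])\ge c'M$, with $c'$ independent of the small $\varepsilon$. Every arc with $M$ edges has $X\ge-CM$. Summing over $i$, we find that outside a negligible event,
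$$\text{a geodesic with }n\ge L^{1/4}\text{ edges and }X\le L^{1/5}\text{ has at least }\varepsilon n\text{ improvable vertices.}\tag{6.2}$$

At an improvable vertex $a=\gamma_i$ we define a *surgery*. Let $\pi$ be a fixed shortest lattice path from $a$ to $\gamma_{i+M}$.

- Resample each edge of $\pi$ with time greater than $r+\eta$, conditionally on being at most $r+\eta$.
- Resample each edge of $Q_a$ outside $\gamma\cup\pi$ with time less than $S$, conditionally on being at least $S$.

Both conditioning events have probability at least some $p_0>0$, independent of $L$.

**Lemma 6.1.** *Let $\gamma$ be a geodesic in a finite graph containing $Q_a$. After the surgery, the geodesic $\gamma'$ with the same endpoints is faster by at least $\eta$. It meets $Q_a$, and all its edges are in $\gamma\cup Q_a$.*

*Proof.* The shortcut $\pi$ gains at least $\eta$, so $\gamma'$ uses an edge of $\pi$.

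Consider an arc of $\gamma'$ between consecutive visits to $\gamma$, other than an edge of $\gamma$. It must use an edge of $\pi$, since otherwise the corresponding arc of $\gamma$ would be better.

Suppose that it leaves $Q_a$. Then, in one direction or the other, it contains a path from some $y\in\pi$ to some $y'\in\gamma\cup\pi$ which leaves $Q_a$ and has no interior vertex in $\gamma\cup\pi$. Let $p$ be the first vertex of this path on $\partial Q_a$, and let $\tau$ denote the times before the surgery. By (R2), the new time of this path is at least
$$S(|p-a|-M)+\tau(p,y')>SM+\tau(a,y').$$
If $y'\in\pi$, following $\pi$ costs at most $SM$. If $y'\in\gamma$, following $\pi$ to $a$ and then $\gamma$ costs at most $SM+\tau(a,y')$. Both cases contradict the optimality of $\gamma'$. ∎

### 6.2. Schemes of surgeries

We work in a finite box $B_{CL}$, with $C$ large, and write $\omega$ for the configuration of the $\tau(e)$. Let $\omega_{\le t}$ and $\omega_I$ be its restrictions to the indicated layers. Fix $z$ of level $1$ in a sector, and let $Y_t$ be the first vertex of level $t$ on the geodesic from $0$ to $[Lz]$.

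The part of this geodesic before $Y_t$ is the geodesic to $Y_t$ in the layers up to $t$. So the *state* $(\omega_{\le t},Y_t)$ determines $Y_s$ for $0\le s\le t$.

We shall fix a length $R_0$ of order $L^{1/2}$ and a partition of the levels into *blocks* of that length. A state $(\omega_{\le t},y)$ is *admissible* if its geodesic has three properties:

- it reaches level $t$ for the first time at $y$;
- each of its arcs, with $n$ edges, rises by at least $c_1n-L^{1/5}$ levels;
- it has at least $cR_0$ improvable vertices in the middle third of each interval of $R_0$ levels contained in $[0,t]$.

Fix a small $\delta>0$. By Proposition 3.1, (2.2), (2.4) and (6.2), there is an event $\mathcal G$ of probability tending to $1$ on which all the states $(\omega_{\le t},Y_t)$, $t\le L$, are admissible and have excess at most $L^\delta$.

In an admissible state, perform surgeries in the middle thirds of distinct blocks. The visits of the geodesic to each $Q_a$ lie on an arc with $O(L^{1/5})$ edges. So Lemma 6.1 applies to the surgeries one after the other. Each of them gains $\eta$, and **the first vertices at the block boundaries do not change**.

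A *scheme* on a union of blocks $I=(s,t]$ assigns to each admissible state $(\omega_{\le t},y)$ a random triple $(\omega'_I,g,m)$. Here $\omega'_I$ results from $g\ge1$ such surgeries in $I$, and $m\ge0$. We require, for every $(\omega_{\le s},y,\omega'_I)$, that
$$\sum_{\omega_I}\mathbb P(\omega_I)\,\mathbf E\big[e^{-m};\ \text{the output is }\omega'_I\big]\le\mathbb P(\omega'_I).\tag{6.3}$$
The sum is over admissible states, and $\mathbf E$ averages over the randomness of the scheme.

On a single block, perform one surgery at a uniformly chosen improvable vertex of the middle third. This is a scheme with $g=1$ and a constant $m=m_0$. Indeed, the output determines the new geodesic, which leaves $O(R_0)$ possibilities for $a$. Each is chosen with probability $O(1/R_0)$. For a given $a$, summing over the old times in $Q_a$ costs a factor at most $1+1/p_0$ per edge.

Our goal is a scheme with $g$ polynomially large and $m=O(\log L)$.

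### 6.3. An entropy estimate

For $I=(s,t]$ of length $R$, put
$$\mathcal F=(\omega_{\le s},Y_{s-R}),\qquad U=\omega_{(s,t+2R]},\qquad V=Y_{t+R},\qquad \varphi_I=\frac{\mathbb P(U,V\mid\mathcal F)}{\mathbb P(U)}.$$
We call $(\omega_{\le t+2R},V)$ the *extended state* of $I$. It determines $(\mathcal F,U,V)$.

Write $\varphi_I$ as the product of $\mathbb P(U\mid\mathcal F)/\mathbb P(U)$ and $\mathbb P(V\mid\mathcal F,U)$. The negative part of the logarithm of the first factor has mean at most $1$. With $\mathsf H$ denoting Shannon entropy, $s'=s-R$ and $t'=t+2R$, we get
$$\mathbb E|\log\varphi_I|\le2+\big[\mathsf H(Y_{s'}\mid\omega_{\le s'+R})-\mathsf H(Y_{s'}\mid\omega_{\le s'+4R})\big]+\big[\mathsf H(Y_{t'-R}\mid\omega_{\le t'})-\mathsf H(Y_{t'-4R}\mid\omega_{\le t'})\big].$$
Both brackets are nonnegative. For fixed $s'$, the first one telescopes over dyadic $R$, with sum $O(\log L)$. For fixed $t'$, so does the second.

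Let $\kappa$ be a large integer, $J=\lfloor\log_2L/(3\kappa)\rfloor$, and $R_j=2^{\kappa j}R_0$. Start with an interval of length $R_J$. Cut each interval of length $R_{j+1}$ into $2^\kappa$ equal parts, and call the first $b=2^\kappa-2$ parts its *children*. This defines a tree of intervals, whose leaves are blocks.

Choose the left end of the root uniformly in $[L/4,L/2]$, and choose $R_0$ uniformly among the first $\kappa$ powers of $2$ exceeding $L^{1/2}$. Averaging the previous bound shows that some deterministic choice satisfies
$$\sum_{j<J}\ \operatorname*{average}_{|I|=R_j}\ \mathbb E|\log\varphi_I|\le C_4J,\tag{6.4}$$
where $C_4$ does not depend on $\kappa$. We fix this choice.

Call the extended state *typical* if $(\omega_{\le t+R},V)$ is admissible and $|\log\varphi_I|\le u$. Given a scheme on $I$, define the *load* of an extended state whose layers in $I$ are $\omega'_I$ by
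$$c_I=\frac1{\mathbb P(\omega'_I)}\sum_{\omega_I}\mathbb P(\omega_I)\,\mathbf P(\text{the output is }\omega'_I).$$
The sum is over those $\omega_I$ which give a typical extended state when substituted for $\omega'_I$. Then
$$\mathbb E[c_I;\ \text{typical}]\le e^{2u}.\tag{6.5}$$
To see this, note that surgeries preserve $\mathcal F$ and $V$. Bound the probability of a typical output state by $e^u\mathbb P(\mathcal F)\mathbb P(U')$, where $U'$ is its value of $U$, and sum over outputs. Then use $\mathbb P(U)\le e^u\mathbb P(U,V\mid\mathcal F)$ for the typical input.

Call $I$ *loaded* if $c_I>\Lambda$, and *sound* if it is typical and not loaded. For any scheme,
$$\mathbb P(\mathcal G,\ I\text{ is not sound})\le\mathbb E|\log\varphi_I|/u+e^{2u}/\Lambda.\tag{6.6}$$

### 6.4. Construction of the schemes

Put $B=8\log4$ and $\delta_1=e^{-B}/2$. Choose $u$, then $\Lambda\ge1$, so that
$$2(1+1/\delta_1)(C_4/u+e^{2u}/\Lambda)\le1/8.$$
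Finally choose $\kappa$ with $\delta_1b\ge3$, and put $m_*=B+\log\Lambda$.

Suppose that the children of an interval have schemes. The state of the parent determines their extended states. Call the parent *steady* if at most $\delta_1b$ children are not sound. Choose a uniform ordered pair $(i,i')$ of distinct children, and run their schemes independently on the original state.

- If $m_i,m_{i'}\le m_*$, apply both outputs. Set $g=g_i+g_{i'}$ and $m=m_i+m_{i'}+\log4$.
- Otherwise apply only the output of $i$. Set $g=g_i$ and
$$m=m_i+\log4-B\,\mathbf 1\{m_i>m_*,\ i\text{ is sound, the parent is steady}\}.$$

**Lemma 6.2.** *This is a scheme on the parent.*

*Proof.* Fix the past, the endpoint and the output in (6.3). They determine the first vertices at all block boundaries, and these are the same for every input. We show that each of four kinds of transitions contributes at most $1/4$ of the right-hand side.

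*Two outputs are applied.* For each pair, use (6.3) for the later child, keeping the original times in the earlier child fixed. Then use (6.3) for the earlier child.

*One output is applied, without the discount $B$.* Use (6.3) for each child and average.

*There is a discount, and $i$ is not loaded in the output.* Here $e^{-m}\le1/(4\Lambda)$ and the input is typical for $i$. The contribution of child $i$ is at most $c_i/(4\Lambda b)\le1/(4b)$.

*There is a discount, and $i$ is loaded in the output.* The children of rank at most $i-3$ have the same extended states in the input and the output. Since the input is steady, $i$ is among the first $\delta_1b+3$ loaded children of the output. By (6.3), the total contribution is at most $(\delta_1b+3)e^B/(4b)\le1/4$. ∎

### 6.5. End of the proof

Condition on $\mathcal G$. Let $(g^{(j)},m^{(j)})$ be the result of the scheme on a uniform interval of the tree of length $R_j$. In the construction of generation $j+1$, let $p_j$ be the probability that two outputs are applied. Let $\beta_j$ be the probability that $i$ is not sound or the parent is not steady. By (6.4), (6.6) and Markov's inequality, $\sum_{j<J}\beta_j\le J/8$.

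By symmetry between $i$ and $i'$, the event $m_i>m_*$ has probability at least $(1-p_j)/2$. Hence
$$\mathbb Em^{(j+1)}\le\mathbb Em^{(j)}+B/8+m_*p_j-B\Big(\frac{1-p_j}2-\beta_j\Big).$$
Since $m^{(J)}\ge0$, summing gives
$$(m_*+B/2)\sum_{j<J}p_j\ge BJ/4-m_0,\qquad\mathbb Em^{(J)}\le C\log L.$$
Next, $\log(g_i+g_{i'})\ge\log2+\frac12(\log g_i+\log g_{i'})$. By symmetry again,
$$\mathbb E\log g^{(J)}\ge\log2\sum_{j<J}p_j\ge2c_2\log L,$$
where $c_2>0$ does not depend on $\delta$. As $g^{(J)}\le L$, the event that $g^{(J)}\ge L^{c_2}$ and $m^{(J)}\le C\log L$ has probability bounded below.

On this event, the output has a path from $0$ to the endpoint $y$ of the state with excess at most $L^\delta-\eta L^{c_2}$. Summing (6.3) for the root over the past, over $y$ and over such outputs, we obtain
$$\sum_{y\in B_{CL}}\mathbb P\big(X(0,y)\le L^\delta-\eta L^{c_2}\big)\ge L^{-C}.$$
For $\delta<c_2$, this contradicts (2.3) and $\mathbf S(\delta)$. ∎

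## 7. Faces that meet the cone, proof of Proposition 3.3

Suppose that $F$ meets $\mathcal K\setminus\{0\}$ but is not contained in $\mathcal K$. Then $r>0$, and we may take $v\in\mathcal K$ and $w\notin\mathcal K$.

We have $\ell(e_1)>r$, since otherwise $\ell\le r|\cdot|$ and $F\subset\mathcal K$. A straight path in direction $e_1$ with times close to $r$ therefore shows that
$$\Psi(L)\ge c\log L.\tag{7.1}$$

Let $\sigma_i=1$ if $v_i\ge0$ and $\sigma_i=-1$ otherwise, and put $\phi(x)=\ell(x)-r\,\sigma\cdot x$. Then $\phi(v)=0$ and $\phi(w)>0$. For a path with displacement $x$, put
$$X_0=T-r\,\sigma\cdot x=\hat X+\phi(x).$$
We have $X_0\ge0$. If $X_0<r$, the path is oriented according to $\sigma$, so its level never decreases.

Fix a sufficiently large $k$, and put $W=\lceil C(\Psi(L^4)+\log^CL)\rceil$. By Lemma 2.3 and (2.3), with probability at least $1-L^{-k}$,
$$\hat X\ge-W\ \text{ for all paths in }B_{L^4/2},\qquad X(a,b)\ge-W\ \text{ for all }a,b\in B_{L^2}.\tag{7.2}$$
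By Proposition 3.1, $W=L^{o(1)}$.

### 7.1. Three kinds of paths

*The base.* Consider the geodesic, at scale $L^3$, between the points of $\mathcal C$ closest to $0$ and $[L^3v]$. By Lemma 2.2, it typically has no heavy edge, satisfies $X_0\le L^{1.6}$, and has total $\phi$-increment $O(\log^CL)$.

Cut it into arcs of $L$ edges; there are at least $cL^2$ of them. All but $O(L^{1.6})$ have $X_0<r$. By (7.2), the quantities $\hat X+W$ of the arcs are nonnegative, and their mean is $W+o(1)$. So some arc has $X_0<r$ and $\hat X\le3W$. All its subarcs have $-W\le\hat X\le5W$, and hence $|\phi|\le6W$. By (2.2), it rises by at least $cL$ levels.

A union bound over its starting point shows that the following *base event* has probability $p\ge L^{-C}$, with $C$ independent of $k$. There is a $\sigma$-oriented path from $0$ to level $\lfloor cL\rfloor$, with $\hat X\le5W$, inside the slab $\mathcal U=\{|\phi|\le6W\}$.

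*The gain.* Put $n=\lfloor L^{1/(10A_0)}\rfloor$. There is an $x$ such that, with probability at least $L^{-1/10}$, some path in $B_n$ from $0$ to $x$ has $\hat X\le-\Psi(n)/2$. By (2.2), $\lambda(x)\ge-W$. On (7.2), all its arcs have $\hat X\le2W$, and hence $\phi\ge-2W$.

The *gain event* is the existence of such a path inside $B_n\cap\{-2W\le\phi\le\phi(x)+2W\}$. Its probability $q$ is at least $L^{-1/9}$.

*The transfer.* Take $z$ of level $1$ in a sector, so that $\phi(z)>0$. Put $y_0=[CWz]$, with $C$ so large that $\phi(y_0)\ge21W$ and $H:=\lambda(y_0)\ge W$. Fix $\delta\in(0,1/2)$.

With probability at least $1-W^{-10}$, there is a path in the layers $(0,H]$ and in $B_{CW}$ with the following properties. It goes from level $0$ to level $H$, its endpoints are within $W^\delta$ of $0$ and $y_0$, and $\hat X\le W^\delta$. To find it, take at scale $CW$ the geodesic between the points of $\mathcal C$ closest to $[-W^{\delta/2}z]$ and $[y_0+W^{\delta/2}z]$. Keep the arc from its last visit to level $0$ to its next visit to level $H$. Lemma 2.2(1), (2.2), (2.4) and $\mathbf S(\delta/4)$ give the stated properties.

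We use two versions of the *transfer event*, with displacement $y$ and probability $\pi$.

- **(I)** Fixing the endpoints and translating, we find $y$ of level $H$, within $2W^\delta$ of $y_0$, such that a path from $0$ to $y$ in these layers has $\hat X\le W^\delta$ with probability $\pi\ge W^{-2d}$.
- **(II)** We keep the event above, with $y=y_0$ and $\pi\ge1-W^{-10}$. It implies $X(0,y)\le CKW^\delta$ at scale $L$.

In both versions $\phi(y)\ge20W$. The gain and transfer events are decreasing.

### 7.2. Switching between slabs

Put $m=W^2$ and $\xi=2y+x$. The slabs $\mathcal U+i\xi$, $0\le i\le m$, are disjoint. For each $1\le i\le m$, choose a set of $n_1=\lfloor L^{1/2}\rfloor$ levels in $(0,\lfloor cL\rfloor)$. Take all these levels at least $L^{1/4}$ apart, with those for $i$ below those for $i+1$.

Let $\mathbf t=(t_1,\dots,t_m)$ be a choice of one level in each set, and put $t_0=-\infty$, $t_{m+1}=+\infty$. Define an i.i.d. environment on $\mathcal U$ by copying the layers $(t_i,t_{i+1}]$ from $\mathcal U+i\xi$. If the base event occurs in this environment, choose a witness by a fixed rule, and let $a_i$ be its last vertex of level $t_i$.

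Let $E_{\mathbf t}$ be the event that the base event occurs and that, for every $i$, a transfer, a gain and a second transfer occur in succession from $a_i+(i-1)\xi$ to $a_i+i\xi$.

The transfers use layers that were not copied, because $\lambda(\xi)\ge H$. The $i$-th gain lies strictly between the slabs $\mathcal U+(i-1)\xi$ and $\mathcal U+i\xi$. Conditioning on the copied environment and using the FKG inequality gives
$$\mathbb P(E_{\mathbf t})\ge p\,(\pi^2q)^m.$$

Now condition on the times in all the slabs. This fixes the positions of the gains for both $\mathbf t$ and $\mathbf t'$. Gains corresponding to different pairs $(i,t_i)$ depend on disjoint sets of edges outside the slabs. Therefore
$$\mathbb P(E_{\mathbf t}\cap E_{\mathbf t'})\le q^{\,2m-\#\{i:\ t_i=t'_i\}}.$$
Since $m/(qn_1)\to0$, the second moment inequality yields
$$\mathbb P\Big(\bigcup_{\mathbf t}E_{\mathbf t}\Big)\ge\frac{p^2\pi^{4m}}{(1+1/(qn_1))^m}\ge\tfrac12p^2\pi^{4m}.\tag{7.3}$$

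### 7.3. End of the proof

With version (I), (7.3) gives a path in $B_{L^2}$ with $\hat X\le5W-m(\Psi(n)/2-2W^\delta)$, with probability at least $L^{-C}W^{-8dm}$. Comparing with Lemma 2.3 at scale $L^4$ and dividing by $m$, we get
$$\Psi(n)\le CW^\delta+C\,\frac{\log W}{\log L}\,\Psi(L^4).$$
Recall that $\log W=o(\log L)$ and $W\le C(\Psi(L^4)+\log^CL)$. Taking $\delta$ small and using (7.1), we deduce that $\Psi(L^4)/\Psi(n)\to\infty$. Since $n$ is a fixed power of $L$, iteration shows that $\Psi(L)$ grows faster than every power of $\log L$.

With version (II), (7.3) gives, with probability at least $L^{-C}$, a point $a\in B_{L^2}$ such that
$$X(0,a)\le5W-m\big(\Psi(n)/2-CKW^\delta\big).$$
For $k>C$, comparison with (7.2) yields $\Psi(n)\le CKW^\delta$. By the previous step, the right-hand side is at most $\Psi(L^4)^{3\delta}$ for large $L$. As $\delta$ is arbitrary,
$$\log\Psi(L^4)/\log\Psi(n)\to\infty.$$
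By iteration, $\log\Psi(L)$ grows faster than every power of $\log L$. This contradicts $\Psi(L)\le CL$. ∎
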